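# The optimal exponent in the parabolic Aleksandrov estimate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P=\partial_t-a^{ij}(t,x)\partial_{ij}$ have measurable coefficients with eigenvalues in $[\lambda,\Lambda]$. We prove that $\|Pu\|_{L^p}$ controls the maximum of $u$ whenever
$$p>1+n\max\Big\{\frac12,\ \frac{\sqrt\Lambda-\sqrt\lambda}{\sqrt\Lambda+\sqrt\lambda}\Big\}.$$
This range is exact for every ellipticity ratio in space dimensions $n\le4$. In every dimension it is exact when $\Lambda/\lambda\le9$ or $\Lambda/\lambda>(n-1)^2$. We also prove an endpoint estimate, and we find the exact interval of exponents in the isomorphism theorem for the one-dimensional initial-boundary value problem.

## 1. Introduction

Let $G\subset\mathbb R^n$ be bounded and open. Put $\Omega=(0,T)\times G$ and $\partial_p\Omega=(\{0\}\times\overline G)\cup([0,T]\times\partial G)$. We consider
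$$Pu=u_t-\operatorname{tr}\big(A(t,x)D^2u\big),\qquad \lambda I\le A\le\Lambda I,$$
where $0<\lambda<\Lambda$ and $A$ is symmetric and measurable. All functions are real. The space $W^{1,2}_p$ consists of the functions with $u,u_t,Du,D^2u\in L^p$.

For smooth coefficients, well-posedness of the initial-boundary value problem is known in very fine scales of spaces. Los and Murach [17] proved isomorphism theorems in Hörmander spaces, and these were extended to general parabolic problems in [16]. We ask what is needed of the right-hand side when parabolicity is the only assumption on the coefficients. The basic stability estimate in this setting is
$$\sup_\Omega u\le\sup_{\partial_p\Omega}u+C\,T^{1-\frac{n+2}{2p}}\,\|(Pu)_+\|_{L^p(\Omega)},\tag{1}$$
with $C$ independent of $A$. The problem is to find the exponents $p$ for which it holds.

### Previous results

Krylov [13] proved the maximum estimate for $p=n+1$ in 1976. Following Fabes and Stroock [11], Escauriaza [10] lowered the exponent to $n+1-\varepsilon$, with an unspecified $\varepsilon(n,\Lambda/\lambda)>0$; see also [7]. The heat equation shows that $p>1+n/2$ is necessary. Elliptic examples rule out every $p<n$ when $\Lambda/\lambda$ is large; see the discussion in [15].

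The elliptic form of the problem is Pucci's conjecture of 1966 [19]. It was proved in the plane by Astala, Iwaniec and Martin [3], and recently in all dimensions by Chen, Trudinger and Wang [6]; see also Hung and Wu [12].

The most precise parabolic result is due to Dong and Li [9] and concerns $n=1$. Put $\kappa=\sqrt{\lambda/\Lambda}$. They show that the estimate holds for $p>2-c\kappa$, with a small absolute constant $c$, and fails for $p\le2/(1+\kappa)$. They point out that the optimal exponent appears to be unknown even in one space dimension.

### New results

Put
$$k=\frac{\sqrt\Lambda-\sqrt\lambda}{\sqrt\Lambda+\sqrt\lambda},\qquad p_*=1+n\max\{k,\tfrac12\}.$$
Note that $k\le\frac12$ exactly when $\Lambda/\lambda\le9$. We use the Lorentz norm $\|f\|_{L^{p,1}}=\int_0^\infty|\{|f|>s\}|^{1/p}\,ds$.

**Theorem 1.** *Let $n\ge1$.*

*(a) If $p_*<p<\infty$, then (1) holds for all $u\in C(\overline\Omega)\cap W^{1,2}_{p,\mathrm{loc}}(\Omega)$, with $C=C(n,p,\lambda,\Lambda)$.*

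*(b) If $\Lambda/\lambda\ne9$, the same functions satisfy the endpoint estimate*
$$\sup_\Omega u\le\sup_{\partial_p\Omega}u+C(n,\lambda,\Lambda)\,T^{1-\frac{n+2}{2p_*}}\,\|(Pu)_+\|_{L^{p_*,1}(\Omega)}.$$

*(c) Suppose that $\Lambda/\lambda\le9$ or $\Lambda/\lambda>(n-1)^2$; one of these always holds when $n\le4$. If $1\le p\le p_*$, then (1) does not hold with a constant independent of $A$, even for smooth $u$ on a fixed cylinder.*

In particular, in every dimension:

- every operator with $\Lambda/\lambda\le9$ satisfies (1) in the same range of $p$ as the heat operator;
- as $\Lambda/\lambda\to\infty$, the optimal exponent is $n+1-2n\sqrt{\lambda/\Lambda}+O(\lambda/\Lambda)$, so Krylov's exponent $n+1$ cannot be lowered uniformly in the ellipticity.

When $n\ge5$ and $9<\Lambda/\lambda\le(n-1)^2$, parts (a) and (b) hold, but we do not claim that they are optimal.

Our second result is an isomorphism theorem. Let $\mathring W_p$ be the space of $u\in W^{1,2}_p(\Omega)$ that vanish on $\partial_p\Omega$.

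**Theorem 2.** *Let $G$ have smooth boundary, and let $\alpha:\Omega\to[\lambda,\Lambda]$ be measurable. Then*
$$\partial_t-\alpha\Delta:\ \mathring W_p\to L^p(\Omega)$$
*is an isomorphism whenever $1+k<p<1+1/k$.*

For $n=1$ this is the general operator $P$, and the question of the range of $p$ was raised by Krylov [14]. Dong and Li [9] proved solvability for $|p-2|<c\kappa$ and gave counterexamples at $2/(1+\kappa)=1+k$ and $2/(1-\kappa)=1+1/k$. Theorem 2 closes this gap.

### Method

To prove Theorem 1 we deform a subsolution by alternating many small steps of two kinds. The first is a sup-convolution. The second solves an obstacle problem for the heat operator, which spreads out the large values of $u_t-\Delta u$. We find a functional that grows at rate at most $1+nk$ under the first step and does not increase under the second. It controls how much the maximum can drop during the deformation.

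Sup-convolutions, and matrix inequalities like Lemma 4(i), are standard in viscosity theory [8]. Ouyang, Spector and Stockdale [18] used an obstacle problem in place of a Calderón–Zygmund decomposition, and this suggested our second step. The examples are staircase laminates, as in [2] and [9]. The proof of Theorem 2 combines the idea of [18] with Burkholder's function, which is also the key to the recent proof of Iwaniec's conjecture [1].

## 2. An obstacle problem

In this section $D$ is a flat torus or a bounded smooth domain, and $\mathring W_2$ refers to $(0,T)\times D$. On the torus only the initial condition is imposed. The following lemma is classical.

**Lemma 3.** *Let $\psi:\mathbb R\to[0,\infty]$ be convex and lower semicontinuous, with $\psi(0)=0$. For every $g\in L^2$ there is $w\in\mathring W_2$ such that*
$$g-(w_t-\Delta w)\in\partial\psi(w)\quad\text{a.e.}$$
*Moreover, $w_t=0$ and $D^2w=0$ a.e. on $\{w=0\}$.*

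*Proof.* Let $b_\eta$ be the Yosida approximation of $\partial\psi$. It is Lipschitz and nondecreasing, and $b_\eta(0)=0$. Solve $(\partial_t-\Delta)w_\eta+b_\eta(w_\eta)=g$ in $\mathring W_2$ by Picard iteration. Multiplying by $b_\eta(w_\eta)$ and integrating by parts gives $\|b_\eta(w_\eta)\|_2\le\|g\|_2$. Hence $w_\eta$ is bounded in $\mathring W_2$.

Along a subsequence, $w_\eta\to w$ weakly in $\mathring W_2$ and strongly in $L^2$, and $b_\eta(w_\eta)$ converges weakly in $L^2$. We have $b_\eta(w_\eta)\in\partial\psi(w_\eta-\eta b_\eta(w_\eta))$. Maximal monotone graphs are strongly-weakly closed, so the inclusion follows.

The derivatives of a Sobolev function vanish a.e. on its zero set. Apply this once in $t$ and twice in $x$. ∎

## 3. The functional

In Sections 3–6 we dilate $x$ so that
$$\lambda=(1-k)^2,\qquad\Lambda=(1+k)^2 .$$
The eigenvalues of $\sqrt A-I$ then lie in $[-k,k]$. Put
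$$p_1=1+nk,\qquad\beta=nk^2+2k .$$

A *jet* is a pair $(a,X)$ consisting of a real number and a symmetric matrix. Define
$$\mathcal P(a,X)=a+\min_{\lambda I\le A\le\Lambda I}\operatorname{tr}(AX).$$
This function is Lipschitz and positively homogeneous. If $s>0$ and $I+sX>0$, write
$$X_s=X(I+sX)^{-1}.$$
Since $I-sX_s=(I+sX)^{-1}$, the map $X\mapsto X_s$ is a homeomorphism of $\{X:I+sX>0\}$ onto $\{Y:I-sY>0\}$. Hence, for $\theta>0$, the set
$$\mathcal G_\theta=\{(a,X_\theta):\ I+\theta X>0,\ \mathcal P(a,X)<0\}$$
is open. Define
$$\Psi_\theta(a,X)=\begin{cases}0,&(a,X)\in\mathcal G_\theta,\\[4pt] \exp\dfrac{\theta(a+\operatorname{tr}X)-\beta}{2k},&(a,X)\notin\mathcal G_\theta .\end{cases}$$
This function is upper semicontinuous.

**Lemma 4.** *Let $\theta>0$, let $(a,X)$ be a jet, and put $r=\theta(a+\operatorname{tr}X)$.*

*(i) If $I+\theta X>0$, then $\theta(a+\operatorname{tr}X_\theta)\le\theta\,\mathcal P(a,X)+nk^2$.*

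*(ii) We always have $\Psi_\theta(a,X)\ge1+\dfrac{r-\beta}{2k}$.*

*(iii) If $r\le\beta$, $s=\delta\theta>0$ and $I+sX>0$, then*
$$\Psi_{\theta+s}(a,X_s)\det(I+sX)\le e^{p_1\delta}\,\Psi_\theta(a,X).$$

*Proof.* (i) Put $Z=I+\theta X$, and let $\lambda I\le A\le\Lambda I$. Expanding the squared Hilbert–Schmidt norm of $Z^{-1/2}-Z^{1/2}\sqrt A$ gives $\operatorname{tr}Z^{-1}+\operatorname{tr}(AZ)\ge2\operatorname{tr}\sqrt A$. Therefore
$$\theta\operatorname{tr}X_\theta-\theta\operatorname{tr}(AX)=n+\operatorname{tr}A-\operatorname{tr}Z^{-1}-\operatorname{tr}(AZ)\le\operatorname{tr}\big[(\sqrt A-I)^2\big]\le nk^2 .$$
Now choose $A$ to attain the minimum in $\mathcal P(a,X)$.

(ii) Outside $\mathcal G_\theta$ this is the inequality $e^z\ge1+z$. On $\mathcal G_\theta$, part (i) gives $r\le nk^2=\beta-2k$, so the right-hand side is nonpositive.

(iii) Suppose first that $(a,X)\in\mathcal G_\theta$. Then $X=Y_\theta$, with $I+\theta Y>0$ and $\mathcal P(a,Y)<0$. The matrices commute, so
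$$I+(\theta+s)Y=(I+sX)(I+\theta Y)>0,\qquad X_s=Y_{\theta+s}.$$
Thus $(a,X_s)\in\mathcal G_{\theta+s}$, and both sides vanish.

Now let $(a,X)\notin\mathcal G_\theta$. Let $e^{\ell_1},\dots,e^{\ell_n}$ be the eigenvalues of $I+sX$. Then
$$s\operatorname{tr}(X-X_s)=\sum_i\big(e^{\ell_i}+e^{-\ell_i}-2\big)\ge\sum_i\ell_i^2 .$$
Hence $r'=(\theta+s)(a+\operatorname{tr}X_s)$ satisfies $r'-r\le\delta\beta-\delta^{-1}\sum_i\ell_i^2$. It follows that
$$\frac{r'-r}{2k}+\log\det(I+sX)\le\frac{\delta\beta}{2k}+\sum_i\Big(\ell_i-\frac{\ell_i^2}{2k\delta}\Big)\le\frac{\delta\beta}{2k}+\frac{nk\delta}2=p_1\delta .$$
Exponentiating proves the claim. ∎

## 4. The deformation

Let $\mathbb T=\mathbb R^n/R\mathbb Z^n$ with $R\ge1$, and put $Q=(0,1)\times\mathbb T$. Let $\mathcal C$ be the class of smooth functions on $(-\infty,1]\times\mathbb T$ that vanish for $t\le0$. Constants in this section depend only on $n$ and $k$.

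**Proposition 5.** *Let $k\ne\frac12$. Suppose that $u\in\mathcal C$ and $Pu\le\mathbf 1_F$ everywhere in $Q$, where $F\subset Q$ is measurable. Then*
$$\max u\le C|F|^{1/p_*}.$$

Fix $\varepsilon>0$, which will tend to zero at the end of the proof. Write
$$JU=(U_t-\varepsilon,\,-D^2U),\qquad HU=U_t-\Delta U-\varepsilon,\qquad m_\theta(U)=\int_Q\Psi_\theta(JU).$$
Thus $HU=a+\operatorname{tr}X$ when $JU=(a,X)$. Put $\gamma=2/(n+2)$. We need three elementary facts.

### Heat potentials

If $w\in\mathring W_2$ and $w_t-\Delta w\le\mathbf 1_B$ in $Q$, then
$$w\le C|B|^{\gamma}.\tag{2}$$
Indeed, the heat kernel of $\mathbb T$ has mass one and is at most $Ct^{-n/2}$ for $t\le1$. Splitting Duhamel's integral at time lag $\tau$ gives $w\le\tau+C\tau^{-n/2}|B|$. Now optimize in $\tau$.

### Smoothing

Call $V$ *almost regular* if it is continuous on $(-\infty,1]\times\mathbb T$, vanishes for $t\le0$, and is locally in $W^{1,2}_2$ on an open subset of $Q$ of full measure. Then $JV$ is defined a.e., so $m_\theta(V)$ makes sense.

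**Lemma 6.** *Let $V$ be almost regular, with $HV\le c$ in distributions for a constant $c$. Then there are $V_\eta\in\mathcal C$ such that $HV_\eta\le c$, $V_\eta\to V$ uniformly, and $\limsup_{\eta\to0}m_\theta(V_\eta)\le m_\theta(V)$.*

*Proof.* Convolve $V$ with a standard mollifier of scale $\eta$ supported in $\{\eta<t<2\eta\}$. The result lies in $\mathcal C$, satisfies $HV_\eta\le c$, and converges uniformly. By Lebesgue's differentiation theorem, $JV_\eta\to JV$ a.e. The functions $\Psi_\theta(JV_\eta)$ are bounded by $e^{(\theta c-\beta)/(2k)}$. Upper semicontinuity of $\Psi_\theta$ and the reverse Fatou lemma finish the proof. ∎

### Sup-convolution

For $U\in\mathcal C$, regarded as a periodic function of $x$, and $s>0$, put
$$U^s(t,y)=\max_{x\in\mathbb R^n}\Big(U(t,x)-\frac{|x-y|^2}{2s}\Big).$$

**Lemma 7.** *The function $U^s$ is almost regular, and $\max U^s=\max U$. Write $(a,X)=JU(t,x)$. For a.e. $(t,y)\in Q$ there is $x$ with*
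$$y=x-sDU(t,x),\qquad I+sX>0,\qquad JU^s(t,y)=(a,X_s).\tag{3}$$
*For every $\theta>0$,*
$$m_\theta(U^s)\le\int_{Q\cap\{I+sX>0\}}\Psi_\theta(a,X_s)\det(I+sX)\,dx\,dt.\tag{4}$$
*If $HU^s\le c$ a.e., then $HU^s\le c$ in distributions.*

*Proof.* The function $U^s$ is Lipschitz, is semiconvex in $y$, vanishes for $t\le0$, and has the same maximum as $U$. Every maximizer $x$ satisfies $y=x-sDU(t,x)$ and $I+sX\ge0$.

The smooth map $(t,x)\mapsto(t,x-sDU(t,x))$ of $Q$ into itself has Jacobian $\det(I+sX)$. By the theorems of Sard and Rademacher, a.e. $(t,y)$ is both a regular value of this map and a point of differentiability of $U^s$. At such a point the maximizer is unique, because $x=y+sDU^s(t,y)$, and $I+sX>0$.

By compactness and the inverse function theorem, the maximizer is then a smooth function near $(t,y)$. So $U^s$ is smooth there, with $\partial_tU^s=U_t(t,x)$ and $DU^s=DU(t,x)$. Differentiating once more gives (3), and the area formula gives (4).

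Finally, by semiconvexity, $D^2U^s(t,\cdot)$ is a measure whose singular part is nonnegative. Since $U^s$ is Lipschitz in $t$, the last assertion follows. ∎

### One step of the deformation

**Lemma 8.** *Let $U\in\mathcal C$ satisfy $\theta HU\le\beta$ and $m_\theta(U)<M$. For $\delta>0$ put*
$$\theta'=(1+\delta)\theta,\qquad M'=e^{p_1\delta}M .$$
*Then there is $U'\in\mathcal C$ with $\theta'HU'\le\beta$, $m_{\theta'}(U')<M'$, and*
$$\max U\le\max U'+C\,\frac\delta\theta\,(M')^\gamma .$$

*Proof.* Let $s=\delta\theta$. Since $X_s\le X$, Lemma 7 gives $HU^s\le\beta/\theta$. By (4) and Lemma 4(iii), $m_{\theta'}(U^s)<M'$. Lemma 6 therefore provides $V\in\mathcal C$ with
$$HV\le\beta/\theta,\qquad m_{\theta'}(V)<M',$$
and with $\max V$ as close to $\max U$ as we wish.

Put $g=HV-\beta/\theta'$. Then $g\le\beta\delta/\theta$, and Lemma 4(ii) reads
$$\Psi_{\theta'}(JV)\ge1+\frac{\theta'g}{2k}.\tag{5}$$

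Apply Lemma 3 with $\psi=0$ on $[0,\infty)$ and $\psi=\infty$ elsewhere. We obtain $w\ge0$ such that, with $E=\{w>0\}$,
$$w_t-\Delta w=g\,\mathbf 1_E\ge g\quad\text{a.e. in }Q.\tag{6}$$
Since $g$ is bounded, $w$ is continuous. Extend $w$ by zero to $t\le0$ and set $W=V-w$. Then $W$ is almost regular, and $\theta'HW\le\beta$, with equality a.e. on $E$.

We claim that $m_{\theta'}(W)\le m_{\theta'}(V)$. Outside $E$ we have $JW=JV$ a.e. On $E$ we have $\Psi_{\theta'}(JW)\le1$ a.e. Integrating (6) gives
$$\int_Eg=\int_{\mathbb T}w(1,x)\,dx\ge0 .$$
Hence, by (5),
$$\int_E\Psi_{\theta'}(JW)\le|E|\le\int_E\Psi_{\theta'}(JV).$$
This proves the claim, so $m_{\theta'}(W)<M'$.

Again by (5), $|\{g>0\}|\le m_{\theta'}(V)<M'$. Also
$$w_t-\Delta w\le\frac{\beta\delta}{\theta}\,\mathbf 1_{\{g>0\}} .$$
By (2), $w\le C\delta\theta^{-1}(M')^\gamma$.

Apply Lemma 6 to $W$ to obtain $U'$. The errors in the maximum caused by the two smoothings can be made smaller than $\delta\theta^{-1}(M')^\gamma$. ∎

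### Proof of Proposition 5

*The initial step.* Put $\theta_0=2k$ and $(a,X)=Ju$. Then
$$\mathcal P(a,X)\le a+\operatorname{tr}(AX)\le\mathbf 1_F-\varepsilon .$$
Lemmas 4(i) and 7 give $\theta_0Hu^{\theta_0}\le\theta_0+nk^2=\beta$.

Consider the integrand in (4) with $s=\theta=\theta_0$, and put $Z=I+\theta_0X>0$. Outside $F$ we have $(a,X_{\theta_0})\in\mathcal G_{\theta_0}$, so the integrand vanishes. On $F$,
$$\theta_0(a+\operatorname{tr}X_{\theta_0})\le\theta_0a+n\le\theta_0+\operatorname{tr}A-\operatorname{tr}(AZ)+n\le C-\lambda\operatorname{tr}Z .$$
There the integrand is at most $Ce^{-\lambda\operatorname{tr}Z/(2k)}\det Z$, which is bounded on positive matrices. Thus
$$m_{\theta_0}(u^{\theta_0})\le C_0|F| .$$
Let $M_0=C_0|F|+\varepsilon$. By Lemma 6 there is $U_0\in\mathcal C$ with
$$\theta_0HU_0\le\beta,\qquad m_{\theta_0}(U_0)<M_0,\qquad\max u\le\max U_0+\varepsilon .$$

*The iteration.* Fix $\Theta>\theta_0$ and a positive integer $N$. Choose $\delta$ so that $\theta_j=\theta_0(1+\delta)^j$ satisfies $\theta_N=\Theta$. Apply Lemma 8 successively to obtain $U_1,\dots,U_N$.

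Since $\Theta HU_N\le\beta$, the maximum principle for the heat equation gives $U_N\le\varepsilon+\beta/\Theta$. Therefore
$$\max u\le2\varepsilon+\frac\beta\Theta+C\sum_{j=0}^{N-1}\frac{\delta}{\theta_j}\big(e^{p_1\delta(j+1)}M_0\big)^\gamma .$$
Let $N\to\infty$ and then $\varepsilon\to0$. We obtain
$$\max u\le\frac\beta\Theta+C|F|^\gamma\int_{\theta_0}^\Theta\theta^{\,p_1\gamma-2}\,d\theta .\tag{7}$$

*The choice of $\Theta$.* If $k<\frac12$, then $p_1\gamma<1$ and $\gamma=1/p_*$. Let $\Theta\to\infty$ in (7).

If $k>\frac12$, then $p_1\gamma>1$ and $p_1=p_*$. The right-hand side of (7) is at most
$$C\,\Theta^{-1}\big(1+(\Theta^{p_1}|F|)^\gamma\big).$$
For $0<|F|<1$ take $\Theta=\theta_0|F|^{-1/p_1}$. For $|F|=0$ let $\Theta\to\infty$, and for $|F|\ge1$ let $\Theta\downarrow\theta_0$ in (7). ∎

## 5. Proof of Theorem 1(a) and (b)

By parabolic scaling we may take $T=1$. We may also assume $k\ne\frac12$, because in (a) we can increase $\Lambda$ slightly while keeping $p>p_*$.

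For $f\ge0$ put
$$\mathcal I(f)=\int_0^\infty\min\big\{1,\,|\{f>s\}|^{1/p_*}\big\}\,ds .$$
Then $\mathcal I(f)\le\|f\|_{L^{p_*,1}}$ and $\mathcal I(f+g)\le2\mathcal I(f)+2\mathcal I(g)$. Chebyshev's inequality gives $\mathcal I(f)\le C_p\|f\|_{L^p}$ for $p>p_*$. Both assertions therefore follow from
$$\sup_\Omega u\le\sup_{\partial_p\Omega}u+C\,\mathcal I\big((Pu)_+\big),\qquad C=C(n,k).\tag{8}$$

By uniform continuity of $u$, it suffices to prove (8) on cylinders $\Omega'\Subset\Omega$ with smooth base. Place $G$ in a large torus $\mathbb T$, extend $A$ by the identity matrix, and mollify both $A$ and $u$. The ellipticity bounds are preserved. On $\Omega'$ the mollified functions converge to $u$ uniformly, and the corresponding right-hand sides converge to $Pu$ in $L^p$. By the properties of $\mathcal I$, we may thus assume that $A$ is smooth and that $u$ is smooth on $\overline{\Omega'}$.

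Let $f=(Pu)_+$ on $\overline{\Omega'}$, and let $K_j=\{f\ge2^j\}$ for $j\in\mathbb Z$. These sets are compact, and they are empty for large $j$. Choose $f_j\in C_c^\infty(Q)$ with $\mathbf 1_{K_j}\le f_j\le1$, taking $f_j=0$ when $K_j$ is empty. Let $u_j\in\mathcal C$ solve $Pu_j=f_j$. The classical maximum principle and Proposition 5 give
$$0\le u_j\le\min\big\{1,\,C|\operatorname{supp}f_j|^{1/p_*}\big\}.$$

For every integer $l$ we have $f\le2^l+\sum_{j\ge l}2^jf_j$, and the sum is finite. By comparison,
$$u\le\sup_{\partial_p\Omega'}u+2^l\,t+\sum_{j\ge l}2^ju_j\quad\text{in }\Omega' .$$
Let the supports of the $f_j$ shrink to $K_j$, and then let $l\to-\infty$. Since
$$\sum_j2^j\min\{1,|K_j|^{1/p_*}\}\le2\,\mathcal I(f),$$
we obtain (8). ∎

## 6. Proof of Theorem 1(c)

The Green function of $\partial_t-\lambda\Delta$ is not in $L^{(n+2)/n}$ near its pole. Hence (1) fails for $p\le1+n/2$. This settles the case $\Lambda/\lambda\le9$.

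Now let $\Lambda/\lambda>(n-1)^2$, which means $n(1-k)<2$. By Hölder's inequality, it suffices to disprove (1) for $p=1+nk$ on a fixed cylinder.

Identify $z=(z_0,\dots,z_n)$ with the jet $(z_0,\operatorname{diag}(z_1,\dots,z_n))$, and let $e_0,\dots,e_n$ be the standard basis. In this section the jet of a function $u$ is $(u_t,-D^2u)$. Put
$$b=(1-k)\big(2-n(1-k)\big)>0,\qquad\xi=(b,1,\dots,1),$$
$$d_0=2(1-k),\qquad d_1=\dots=d_n=\frac2{1+k}.$$
Then
$$\mathcal P(\xi-d_0e_0)=b-d_0+n\lambda=0,$$
and, for $i\ge1$,
$$\mathcal P(\xi-d_ie_i)=b+(n-1)\lambda-\Lambda\frac{1-k}{1+k}=0 .$$
Moreover,
$$\sum_{i=0}^n\frac{\xi_i}{d_i}=1-\frac{n(1-k)}2+\frac{n(1+k)}2=p.\tag{9}$$

### A probability measure on jets

Let $0<h\le\epsilon\le\frac12$. Put $\xi^{(0)}=\xi$ and $\xi^{(i+1)}=\xi^{(i)}+h\xi_ie_i$, so that $\xi^{(n+1)}=(1+h)\xi$. For $i=0,\dots,n$ we have the convex combination
$$\xi^{(i)}=\pi_i\,\xi^{(i+1)}+(1-\pi_i)\,\zeta^{(i)},$$
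where
$$\zeta^{(i)}=\xi^{(i)}-(1-\epsilon)d_ie_i,\qquad\pi_i=\Big(1+\frac{h\xi_i}{(1-\epsilon)d_i}\Big)^{-1}.$$
Only one coordinate changes in each of these splittings. Since $\mathcal P$ is Lipschitz, $\mathcal P(\zeta^{(i)})\le C\epsilon$.

Let $\pi=\prod_i\pi_i$. By (9), $1-\pi\le2ph$ and $\log\pi=-hp/(1-\epsilon)+O(h^2)$. Given $\epsilon$, we can therefore choose $h$ so small that
$$\pi\le(1+h)^{-p(1+\epsilon)} .$$

Start from the unit mass at $\xi$ and perform these $n+1$ splittings. Repeat them at $(1+h)\xi$, dilated by the factor $1+h$, and continue for $N$ rounds. The resulting probability measure $\nu$ satisfies
$$\int\mathcal P_+^p\,d\nu\le C\epsilon^ph\sum_{j=0}^{N-1}(1+h)^{-p\epsilon j}+C(1+h)^{-p\epsilon N}\le C\epsilon^{p-1}+C(1+h)^{-p\epsilon N}.\tag{10}$$
This is as small as we wish if we first take $\epsilon$ small and then $N$ large.

### Realization by smooth functions

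Suppose that a smooth function has constant jet $z$ on a bounded open set $O$. Let $z=\sigma z'+(1-\sigma)z''$, where $z'$ and $z''$ differ only in coordinate $i$. Add to the function
$$\tau\,\chi(t,x)\,\rho(t/\tau)\quad\text{if }i=0,\qquad\qquad-\tau^2\chi(t,x)\,\rho(x_i/\tau)\quad\text{if }i\ge1 .$$
Here $\chi\in C_c^\infty(O)$ takes values in $[0,1]$ and equals one on most of $O$. The function $\rho$ is smooth and periodic. Its first derivative (if $i=0$) or second derivative (if $i\ge1$) is a mollified step function, with values $z_i'-z_i$ and $z_i''-z_i$ in the proportions $\sigma$ and $1-\sigma$.

For small $\tau$, the new jet differs from $z$ by at most $|z'-z''|+1$. It equals $z'$ and $z''$ on open subsets of $O$ whose relative measures are arbitrarily close to $\sigma$ and $1-\sigma$.

Take $\Omega=(0,T)\times B_1$ with $T=1/(2b)$, and start from
$$u_0=bt-\tfrac12|x|^2,$$
whose jet is $\xi$. Carry out in this way the finitely many splittings that define $\nu$. We obtain $u\in u_0+C_c^\infty(\Omega)$ for which
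$$\int_\Omega\mathcal P(u_t,-D^2u)_+^p$$
is arbitrarily close to $|\Omega|\int\mathcal P_+^p\,d\nu$.

Let $A$ equal $\Lambda$ on the positive spectral subspace of $D^2u$ and $\lambda$ on its orthogonal complement. Then $Pu=\mathcal P(u_t,-D^2u)$. By (10), $\|(Pu)_+\|_{L^p}$ can be made arbitrarily small. However, $u\le0$ on $\partial_p\Omega$ and $u(T,0)=\frac12$. So (1) fails. ∎

## 7. Proof of Theorem 2

It is classical that $L=\partial_t-\Delta:\mathring W_p\to L^p$ is an isomorphism for $1<p<\infty$. Put $S=(\partial_t+\Delta)L^{-1}$. We claim that
$$\|S\|_{L^p\to L^p}\le\max\Big\{p-1,\ \frac1{p-1}\Big\}.\tag{11}$$

For $v\in\mathring W_2$,
$$\|v_t-\Delta v\|_2^2-\|v_t+\Delta v\|_2^2=2\|Dv(T)\|_2^2\ge0 .$$
This proves (11) for $p=2$. The adjoint of $S=I+2\Delta L^{-1}$ is conjugate to $S$ under the reflection $t\mapsto T-t$. It therefore suffices to treat $1<p<2$ and $f\in L^2(\Omega)$.

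Apply Lemma 3 with $\psi(w)=|w|$. We obtain
$$f=Lw+\mu,\qquad|\mu|\le1,\qquad\mu=\operatorname{sgn}w\ \text{ on }E=\{w\ne0\}.$$
Testing $Lw$ against $\max(-1,\min(1,w/\eta))$ and letting $\eta\to0$ gives $\int_E(Lw)\operatorname{sgn}w\ge0$. Hence
$$|E|\le\int_E|f|.\tag{12}$$
Almost everywhere outside $E$ we have $f=\mu$ and $Sf=S\mu$. The case $p=2$ thus gives
$$\int_{\Omega\setminus E}|Sf|^2\le\|\mu\|_2^2=|E|+\int_{\Omega\setminus E}|f|^2.\tag{13}$$

For $x,y\ge0$ consider Burkholder's function
$$B(x,y)=\begin{cases}y^2-x^2,&x+y\le1,\\1-2x,&x+y>1.\end{cases}$$
It satisfies $B\le1-2x$ everywhere, and $B\le y^2-x^2$ when $x\le1$. Use the first bound on $E$ and the second outside $E$. By (13) and (12),
$$\int_\Omega B(|f|,|Sf|)\le2|E|-2\int_E|f|\le0 .$$

As in [4], direct integration gives
$$\int_0^\infty\tau^{p-1}B(x/\tau,y/\tau)\,d\tau=\frac2{p(2-p)}\Big(y-\frac x{p-1}\Big)(x+y)^{p-1}.$$
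The same integral with $|B|$ in place of $B$ is at most $C_p(x+y)^p$, so Fubini's theorem applies. Replacing $f$ by $f/\tau$ and integrating, we get
$$\int_\Omega\Big(|Sf|-\frac{|f|}{p-1}\Big)\big(|f|+|Sf|\big)^{p-1}\le0 .$$
Burkholder's pointwise inequality [5] states that, for $1<p<2$ and $x,y\ge0$,
$$y^p-\frac{x^p}{(p-1)^p}\le p^{2-p}\Big(y-\frac x{p-1}\Big)(x+y)^{p-1}.$$
This proves (11).

Finally, rescale time so that $\lambda\Lambda=1$. Then $|1-\alpha|\le k(1+\alpha)$, and
$$\partial_t-\alpha\Delta=\frac{1+\alpha}2\Big(I+\frac{1-\alpha}{1+\alpha}\,S\Big)L .$$
If $1+k<p<1+1/k$, then $k\|S\|_{L^p\to L^p}<1$ by (11). The middle factor is therefore invertible by a Neumann series. ∎
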